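\documentclass[12pt,oneside,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,fullpage,hyperref}

\theoremstyle{definition}
\newtheorem{thm}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{rmk}[thm]{Remark}
\newtheorem{defi}{Definition}

\newcommand{\RR}{\mathbb R}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\CC}{\mathbb C}
\newcommand{\PP}{\mathbb P}
\newcommand{\FF}{\mathbb F}
\newcommand{\cC}{\mathcal C}
\newcommand{\cL}{\mathcal L}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cR}{\mathcal R}
\newcommand{\be}{\mathbf e}
\newcommand{\bd}{\mathbf d}
\newcommand{\hG}{\widehat\Gamma}
\DeclareMathOperator{\Trop}{Trop}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\cone}{cone}
\DeclareMathOperator{\tr}{tr}

\title{Realizability of uniquely balanced fans is undecidable}
\author{Claude}
\date{Autonomous unpublished manuscript}

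\begin{document}

\begin{abstract}
We prove that no algorithm decides whether the support of a rational polyhedral fan is the tropicalization of an irreducible variety. This holds over every algebraically closed field, already for uniquely balanced two-dimensional fans of one combinatorial type. In fact, every computably enumerable set is the realizability locus of a one-parameter family of such fans. The proof encodes a projective variety in a fan in a way that survives rescaling of the weights, and encodes Diophantine equations in surfaces on a blown-up abelian variety. As applications, realizability of weighted fans up to a multiple is undecidable exactly when both dimension and codimension are at least two, and the rational algebraic Steenrod problem is undecidable for toric fourfolds.
\end{abstract}
\maketitle

\section{Introduction}

Which fans are tropicalizations of irreducible varieties? Several necessary conditions are known. Such a fan is pure and balanced \cite{MS}, its coordinate projections define an algebraic matroid \cite{Yu}, and it is highly connected through codimension one \cite{MY}. In dimension two, its weights also satisfy a Hodge index condition \cite{BH}. Lee \cite{Lee} recently derived higher connectivity from a combinatorial form of irreducibility: a complex is \emph{uniquely balanced} if its top-dimensional balanced weightings form a line spanned by a positive weighting. Behind these results lies the hope of a characterization, and Yu \cite[Problem 3]{Yu} asks for the right combinatorial substitute for irreducibility.

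We show that no characterization can be effective. Fix an algebraically closed field $k$ with the trivial valuation. Varieties are irreducible, and a fan is \emph{realizable} if its support is $\Trop(X)$ for a subvariety $X$ of a torus over $k$. Weights are not prescribed.

\begin{thm}\label{thm:main}
Let $S$ be a computably enumerable set of positive integers. There are an integer $n$, a two-dimensional rational fan $\Delta$ in $\RR^{n+1}$, and vectors $u,v\in\ZZ^{n+1}$, depending only on $S$ and the characteristic of $k$, with the following property. For every integer $t\geq1$, the image $\Sigma_t$ of $\Delta$ in $\RR^{n+1}/\RR(u+tv)$ is a uniquely balanced fan combinatorially isomorphic to $\Delta$, and
\[\Sigma_t\text{ is realizable over }k\quad\Longleftrightarrow\quad t\in S.\]
In particular, realizability of uniquely balanced two-dimensional fans is undecidable.
\end{thm}

Allowing reducible algebraic sets changes nothing, because any two-dimensional component already realizes a uniquely balanced two-dimensional fan. The ambient dimension in Theorem~\ref{thm:main} is fixed but large. If the weights are prescribed up to scale, we obtain the exact range of dimensions.

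\begin{thm}\label{thm:weighted}
Fix $d\geq2$ and $n\geq d+2$. No algorithm decides whether a given positively weighted balanced $d$-dimensional rational fan in $\RR^n$ is, up to a positive rational multiple of the weights, the tropicalization of a variety over $k$.
\end{thm}

In the remaining dimensions the answer is always yes: one uses rational curves in dimension one and Newton polytopes in codimension one. Theorem~\ref{thm:weighted} also bears on the algebraic Steenrod problem over $\QQ$, which asks whether a multiple of a homology class is represented by a subvariety. For surfaces in products of projective spaces, the Hodge index theorem gives the complete answer \cite{HHMWW}. For surfaces in smooth projective toric fourfolds, the problem is undecidable (see Corollary~\ref{cor:toric}).

Two earlier results are closest to ours. Katz and Payne \cite{KP} show that the realizations of a fan with fixed weights form a scheme of finite type, and that these schemes have arbitrary singularities by Mn\"ev's universality theorem. Fixing the weights bounds the degree, so this produces no undecidability over an algebraically closed field. Boege and Yashfe \cite{BY} prove that recognition of algebraic matroids is undecidable in positive characteristic. Through \cite{Yu}, this yields undecidability in positive characteristic for unions of coordinate subspaces. That route is unavailable in characteristic zero and in dimension two, where algebraicity of matroids is decidable.

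The main difficulty is that a realization may have arbitrarily large weights, so the linear relations used in universality theorems are lost. Lemma~\ref{lem:K4} recovers them, up to a rational power, from the Bergman fan of $K_4$. It is a valuation-theoretic relative of the group configuration theorem as used in \cite{EH,BY}. By assembling copies of $K_4$, we attach to a projective variety $Y$ with very ample bundles $L_i$ a family of uniquely balanced fans. Their realizability detects surfaces in $Y$ on which the $L_i$ become proportional with given ratios (see Propositions~\ref{prop:forward} and~\ref{prop:converse}). We then choose $Y$ so that these surfaces correspond to integer solutions of a Diophantine equation. The idea of modeling integers by endomorphisms of an elliptic curve goes back to Denef \cite{Denef}.

Section~\ref{sec:val} fixes notation and proves the lemma on $K_4$. Section~\ref{sec:fan} constructs the fans, and Section~\ref{sec:back} recovers a surface in $Y$ from a realization. Section~\ref{sec:dioph} chooses $Y$ and proves Theorem~\ref{thm:main}. Section~\ref{sec:four} projects to $\RR^4$ and proves Theorem~\ref{thm:weighted}.

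\section{Valuations and complete quadrilaterals}\label{sec:val}

Throughout, a \emph{valuation} is real-valued and trivial on $k$. Valuations extend to every field extension. For a subvariety $X\subset(k^*)^n$, we use the description
\[\Trop(X)=\{(\nu(x_1),\dots,\nu(x_n))\mid \nu\text{ is a valuation of }k(X)\}\]
(see \cite{BG,MS}). Let $X$ now be projective, and let $K$ be an algebraic closure of $k(X)$. For a $\QQ$-Cartier divisor $D$ and a valuation $\nu$ of $K$, write $\nu(D)$ for the value of a local equation of $D$ at the center of $\nu$. We say that $h\in K^*$ \emph{has divisor} $D$ if $\nu(h)=\nu(D)$ for all $\nu$. Such an $h$ exists if $D\sim_\QQ0$, and it is unique up to $k^*$. We write $h\doteq h'$ if $h/h'\in k^*$. Rational powers are well defined up to $\doteq$. Numerical equivalence is denoted by $\equiv$.

Let $\Sigma$ be a pure two-dimensional pointed rational fan, and choose integral generators $v_\rho$ of its rays. A \emph{top cycle} assigns a real number $w(\rho\rho')$ to each maximal cone so that
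\[\sum_{\rho'\text{ adjacent to }\rho}w(\rho\rho')\,v_{\rho'}\in\RR v_\rho\qquad\text{for every ray }\rho.\]
In the notation of \cite{Lee}, the exterior coefficient of the cone is $w(\rho\rho')v_\rho\wedge v_{\rho'}$. Its usual tropical weight is $w(\rho\rho')$ times the index of $\ZZ v_\rho+\ZZ v_{\rho'}$ in its saturation.

Call a positive rational number \emph{admissible} if its reduced numerator and denominator are nonzero in $k$.

\begin{lem}\label{lem:K4}
Let $K\supset k$ be algebraically closed, and let $y_{ij}=y_{ji}\in K^*$ be indexed by the edges of $K_4$. Assume the following.
\begin{enumerate}
\item[(a)] For every valuation $\nu$ and every triangle $ijl$, the minimum of $\nu(y_{ij}),\nu(y_{il}),\nu(y_{jl})$ is attained at least twice.
\item[(b)] For every $i$, the ratios of the three elements $y_{ij}$ generate a field of transcendence degree two over $k$.
\end{enumerate}
Then there are an admissible $\lambda$ and $p_1,\dots,p_4\in K$ with $p_i-p_j\doteq y_{ij}^\lambda$ for all $i\neq j$. For each triangle $ijl$, this $\lambda$ is the only admissible number for which $y_{ij}^\lambda,y_{il}^\lambda,y_{jl}^\lambda$ are linearly dependent over $k$.
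\end{lem}
\begin{proof}
The ratios within a triangle are algebraically dependent, since otherwise a monomial valuation would violate (a). They are nonconstant by (b). Call $\lambda\in\QQ_{>0}$ an \emph{exponent} of a triangle if the $\lambda$-th powers of its three elements are linearly dependent. All three coefficients of such a relation are nonzero.

Let $\nu$ be any valuation with $\nu(y_{ij}/y_{jl})=1$. On the algebraic closure of $k(y_{ij}/y_{jl})$, it has residue field $k$ and value group $\QQ$. By (a), this field contains a unique $\varepsilon\neq0$ with
\begin{equation}\label{eq:eps}
y_{il}/y_{jl}\doteq1+\varepsilon,\qquad\nu(\varepsilon)>0.
\end{equation}
We claim that any admissible exponent $a/b$ of $ijl$ equals $\nu(\varepsilon)$. Indeed, the linear relation gives $(1+\varepsilon)^a=(1+\eta)^b$ with $\nu(\eta)=a/b$, and $a,b$ are nonzero in $k$. This proves the claim and the uniqueness assertion.

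For existence, normalize $y_{14}=1$. By (b), $y_{12}$ and $y_{13}$ are algebraically independent. Let $\nu$ extend the order of vanishing at the origin on $k(y_{12},y_{13})$. By (a), $\nu(y_{24})=\nu(y_{34})=0$. Moreover, $\nu$ is trivial on the algebraic closure $K_0$ of $k(y_{12}/y_{13})$, so $\nu(y_{23})=1$. For $ij\in\{12,23,31\}$, write $y_{i4}/y_{j4}\doteq1+\varepsilon_{ij}$ as in \eqref{eq:eps}, and put $\lambda_{ij}=\nu(\varepsilon_{ij})$. The residues of $y_{j4}$ and of $\varepsilon_{ij}/(y_{ij}/y_{j4})^{\lambda_{ij}}$ lie in $k^*$. Hence
\[\varepsilon_{ij}=b_{ij}\,y_{ij}^{\lambda_{ij}}+(\text{terms of larger valuation}),\qquad b_{ij}\in k^*.\]
The product of the three elements $1+\varepsilon_{ij}$ is a constant with residue $1$, so it equals $1$. Put $\lambda=\min\lambda_{ij}$. Expanding the product shows that
\[\sum_{\lambda_{ij}=\lambda}b_{ij}\,y_{ij}^\lambda/y_{13}^\lambda\]
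has positive valuation. It lies in $K_0$, so it is zero. Since the ratios are nonconstant, all three terms occur. Thus $\lambda_{12}=\lambda_{23}=\lambda_{31}=\lambda$, and $\lambda$ is an exponent of $123$.

By symmetry, every triangle has an exponent. In positive characteristic, an integer power of Frobenius makes it admissible. By the claim, the admissible exponents of $124$, $134$ and $234$ all equal $\lambda$. So $\lambda$ is admissible and is an exponent of all four triangles.

Put $p_4=0$, and choose $p_i\doteq y_{i4}^\lambda$ scaled so that $p_1-p_2\doteq y_{12}^\lambda$ and $p_1-p_3\doteq y_{13}^\lambda$. By (b), $p_1,p_2,p_3$ are linearly independent. The element $y_{23}^\lambda$ lies in the span of $p_2,p_3$ and in the span of $p_1-p_2,p_1-p_3$. Therefore $y_{23}^\lambda\doteq p_2-p_3$.
\end{proof}

\section{Encoding a variety in a fan}\label{sec:fan}

Let $F$ be the prime field of $k$. Fix a smooth projective geometrically irreducible variety $Y$ over $F$ of dimension at least two, and finitely many very ample line bundles $L_i$ on $Y$. Choose a basis $(s_{il})_l$ of $H^0(Y,L_i)$. These bases embed $Y$ in a product of projective spaces, where it is cut out by finitely many multihomogeneous equations with integer coefficients.

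We want an arrangement of divisors that remembers these equations and has the same combinatorics on every smooth surface in $Y$. The divisors $s_{il}=0$ may meet a surface badly. We therefore split each $s_{il}$ into four generic summands, as in additive secret sharing.

Let $x_i,x_{il1},x_{il2},x_{il3}$ be linear combinations of the basis of $H^0(Y,L_i)$ whose coefficients are independent indeterminates. Let $\Lambda$ be the polynomial ring over $F$ in all these indeterminates, and put
\[x_{il4}=s_{il}-x_{il1}-x_{il2}-x_{il3}.\]
We call the $x_{ilj}$ the \emph{shares} of $L_i$. The \emph{letters} of $L_i$ are $x_i$ and its shares. The \emph{basic sections} of $L_i$ are its letters and the sums $x_i+x_{ilj}$. The letters satisfy two kinds of relations.
\begin{enumerate}
\item[(R1)] The equations of $Y$ with $\sum_jx_{ilj}$ substituted for $s_{il}$. We expand them as sums of monomials with coefficients $\pm1$, allowing repetitions.
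\item[(R2)] For each letter $x$ of $L_i$, its expansion $x+\sum_l\sum_j\gamma_{x,l}\,x_{ilj}=0$ in the chosen basis, where $0\neq\gamma_{x,l}\in\Lambda$.
\end{enumerate}
Multiply these relations by monomials in the $x_i$ so that all of them have the same degree $N\geq1$ in the letters of every $L_i$. Let $B$ bound their numbers of terms. Put $\cL=\bigotimes_iL_i^{\otimes N}$ and $\Omega=\{\pm1,\pm\gamma_{x,l}\}$.

\begin{defi}
A \emph{step} is a section $\gamma\prod_xx^{m_x}$ of $\cL$, where $\gamma\in\Omega$ and the product consists of $N$ basic sections of each $L_i$, with repetitions allowed. Let $\Gamma$ be the graph whose vertices are the sums of at most $B+1$ steps, including $0$. Two vertices are adjacent if their difference is a step.
\end{defi}

Distinct basic sections have no common components, so a step determines $\gamma$ and its exponents $m_x$. Each relation says that a sum of at most $B$ steps vanishes. The graph $\Gamma$ is finite and connected, with more than one edge.

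We enlarge $\Gamma$ to a graph $\hG$ by adding vertices called \emph{apexes}. There are two apexes $z_e^1,z_e^2$ for every edge $e$ of $\Gamma$, and two further apexes $z_*^1,z_*^2$. We add the following \emph{new edges}.
\begin{itemize}
\item Each $z_e^j$ is joined to the two endpoints of $e$.
\item Distinct apexes $z_e^j$ and $z_{e'}^{j'}$ are joined if $e$ and $e'$ are equal or share a vertex.
\item Each $z_*^j$ is joined to all other apexes.
\end{itemize}
A \emph{block} is a copy of $K_4$ in $\hG$ containing at least two apexes.

Let $\cC$ be the set of basic sections and new edges, and let $(\be_C)$ be the standard basis of $\RR^\cC$. Let $\cR$ consist of the following vectors.
\begin{enumerate}
\item[(T1)] $\be_{x_i}+\be_x+\be_{x_i+x}$, for each share $x$ of $L_i$.
\item[(T2)] $\be_C+\be_{C'}+\be_{C''}$, for each triangle of three new edges $C,C',C''$.
\item[(T3)] $m_x(\be_{zf}+\be_{zg})+\be_x$, for each edge $e=fg$ of $\Gamma$, each $z\in\{z_e^1,z_e^2\}$, and each basic section $x$ with exponent $m_x>0$ in $f-g$.
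\end{enumerate}
These vectors have distinct three-element supports. Two elements of $\cC$ are \emph{linked} if they lie in one of these supports. That support is unique, except for the pairs $\{zf,zg\}$ in (T3).

\begin{defi}
Let $\Delta$ be the fan in $\RR^\cC$ with maximal cones $\cone(\be_C,\be_{C'})$ for unlinked $C\neq C'$, and $\cone(\be_C,r)$ for $r\in\cR$ with $r_C>0$. Given positive rational numbers $c=(c_i)$, put $\delta=N\sum_ic_i$. Define $\bd=(d_C)\in\QQ^\cC$ by $d_C=c_i$ for basic sections of $L_i$ and $d_C=\delta$ for new edges. Let $\Sigma(c)$ be the image of $\Delta$ in $\RR^\cC/\RR\bd$.
\end{defi}

Every point of $|\Delta|$ is nonnegative and has at most three nonzero coordinates, while $\bd$ is strictly positive. Hence the projection is injective on $|\Delta|$, and $\Sigma(c)$ is a fan combinatorially isomorphic to $\Delta$.

\begin{prop}\label{prop:balanced}
The fan $\Sigma(c)$ is uniquely balanced for every $c$.
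\end{prop}
\begin{proof}
Use the images of $\be_C$ and $r\in\cR$ as ray generators. Any three vectors $\be_C$ are linearly independent modulo $\bd$. Thus balancing at $r$ means that the coefficient of $\cone(\be_C,r)$ is $\kappa_rr_C$ for one scalar $\kappa_r$. For $C\neq C'$, let $W_{CC'}$ be the coefficient of $\cone(\be_C,\be_{C'})$ if the pair is unlinked, and $\sum_r\kappa_rr_Cr_{C'}$ if it is linked. Balancing at $\be_C$ reads
\[\sum_{C'\neq C}W_{CC'}\be_{C'}\in\RR\be_C+\RR\bd.\]
This says that $W_{CC'}=\mu_Cd_{C'}$ for some $\mu_C$. By symmetry of $W$, balancing at all $\be_C$ is equivalent to $W_{CC'}=\mu d_Cd_{C'}$ for one scalar $\mu$. Each support contains a pair lying in no other support, so $\mu$ determines the cycle.

For $\mu=1$, take $\kappa_r=c_i^2$, $\delta^2$ and $\delta d_x/m_x$ in the cases (T1), (T2) and (T3), respectively. The only equation left to check is
\[W_{zf,zg}=\sum_{m_x>0}\frac{\delta d_x}{m_x}\,m_x^2=\delta\sum_xm_xd_x=\delta^2.\]
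So this positive top cycle exists and spans the space of top cycles.
\end{proof}

We next identify $\Delta$ geometrically. Let $X\subset Y_k$ be a smooth projective surface. Specialize the indeterminates to general elements of $k$, and then replace the apexes by general sections in $H^0(Y_k,\cL)$. A basic section $x$ defines the curve $X_x=\{x=0\}$ on $X$, and a new edge $vv'$ defines the curve $X_{vv'}=\{v=v'\}$.

\begin{lem}\label{lem:arrangement}
The vectors $(\nu(X_C))_{C\in\cC}$, for valuations $\nu$ of $k(X)$, form exactly $|\Delta|$.
\end{lem}
\begin{proof}
Any three basic sections are independent general sections, unless they form a triple $\{x_i,x,x_i+x\}$. By Bertini's theorem, the basic curves are smooth and pairwise transverse, and at most two pass through any point apart from the ordinary triple points (T1). In particular, steps remain nonzero and distinct on $X$. Hence $f-g$ is nonzero on $X$ whenever $f\neq g$ have distance at most two in $\Gamma$.

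Let $\hG/\Gamma$ be the multigraph of new edges with all vertices of $\Gamma$ identified. Requiring the curves of a set $J$ of new edges to contain a given point imposes affine-linear conditions on the apex sections. Their rank is the rank of $J$ in the cycle matroid of $\hG/\Gamma$. So, for general apex sections, these curves have no common point on a fixed subvariety of dimension less than the rank of $J$. We apply this to $X$, the basic curves, their intersection points, and the curves $f=g$ above.

The only parallel pairs in $\hG/\Gamma$ are the pairs $\{zf,zg\}$ of (T3). A cycle of length three is either a triangle (T2) or a path $f,z,z',g$ with $f\neq g$ at distance at most two in $\Gamma$. The curves of such a path have no common point, because the path has rank two and a common point would lie on $f=g$. This leaves the following possibilities for a point $p\in X$.
\begin{itemize}
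\item If $p$ lies on at least two basic curves, it lies on no other curves.
\item If $p$ lies on exactly one basic curve $X_x$, it lies on at most one further curve, or on exactly two, $X_{zf}$ and $X_{zg}$, where $x$ is a factor of $f-g$.
\item If $p$ lies on no basic curve, it lies on at most two curves, which are not a parallel pair, or on exactly the three curves of a triangle (T2).
\end{itemize}
All curves are smooth, and any two are transverse unless they are a parallel pair. By ampleness, any two curves meet. Therefore every unlinked pair meets in ordinary double points, every $r\in\cR$ occurs at a triple point, and there are no other intersections.

At a double point, valuations give $\cone(\be_C,\be_{C'})$. At a triple point, the curves have equations $y$, $y+\epsilon x^m$ and $x$, where $x,y$ are local coordinates, $\epsilon$ is a unit, and $r=(m,m,1)$. The minimum of $\nu(y)$, $\nu(y+\epsilon x^m)$ and $m\nu(x)$ is attained at least twice. This condition defines the union of the three cones $\cone(\be_C,r)$. Every point of this union comes from a monomial valuation in $(x,y)$ or in $(x,y+\epsilon x^m)$.
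\end{proof}

\begin{prop}\label{prop:forward}
Suppose that $Y_k$ contains a smooth projective surface $X$ such that $L_i|_X\sim_\QQ c_iH$ for all $i$ and one $\QQ$-divisor $H$. Then $\Sigma(c)$ is realizable.
\end{prop}
\begin{proof}
We have $X_C\sim_\QQ d_CH$. Choose a basis $\chi_1,\dots,\chi_n$ of the character lattice $\bd^\perp\cap\ZZ^\cC$. For some positive integer $\mu$, each $\mu\sum_C\chi_{j,C}X_C$ is the divisor of a rational function $h_j$. By Lemma~\ref{lem:arrangement}, the closure of the image of $(h_1,\dots,h_n)$ in the torus has tropicalization $|\Sigma(c)|$.
\end{proof}

A point $a\in\RR^\cC$ has a coordinate $a_{vv'}$ for each new edge. For an edge $fg$ of $\Gamma$, put $a_{fg}=\sum_xm_xa_x$, where the $m_x$ are the exponents of $f-g$.

\begin{lem}\label{lem:blocks}
Fix a block.
\begin{enumerate}
\item[(a)] For $a\in|\Delta|$, the minimum of $a_{vv'}$ over the edges of any triangle of the block is attained at least twice.
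\item[(b)] The three edges at any vertex of the block define a surjection $|\Delta|\to\RR^3/\RR(1,1,1)$.
\end{enumerate}
\end{lem}
\begin{proof}
Apply Lemma~\ref{lem:arrangement} to any smooth surface $X\subset Y_k$, which exists by Bertini's theorem. Then $a_{vv'}$ is the valuation of the divisor of $v-v'$, and (a) is the ultrametric inequality. The block contains at least five new edges, whose curves have no common point. So the three differences at a vertex define a morphism $X\to\PP^2$. It is finite since $\cL$ is ample, and hence surjective. Extending monomial valuations from $\PP^2$ gives (b).
\end{proof}

\section{Back to the variety}\label{sec:back}

We now prove a converse to Proposition~\ref{prop:forward}. For use in Section~\ref{sec:four}, we keep track of which linear equivalences are needed.

\begin{defi}
A \emph{model} of $\Sigma(c)$ consists of a smooth projective surface $X$ over $k$, a $\QQ$-divisor $H$ with $H^2>0$, and effective $\QQ$-divisors $D_C\equiv d_CH$ such that the vectors $(\nu(D_C))_{C\in\cC}$ form exactly $|\Delta|$. For an edge $fg$ of $\Gamma$, put $D_{fg}=\sum_xm_xD_x$. The model is \emph{linear} if, in each block, the six divisors $D_{vv'}$ are $\QQ$-linearly equivalent.
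\end{defi}

\begin{lem}\label{lem:model}
If $\Sigma(c)$ is realizable, then it has a linear model.
\end{lem}
\begin{proof}
Let $X^\circ$ be a realization, which is a surface, and fix $C_0\in\cC$. The function $a\mapsto a_C/d_C-a_{C_0}/d_{C_0}$ is a rational multiple of a character. Let $y_C$ be the corresponding root of a monomial, in a finite extension of $k(X^\circ)$. By resolution of surfaces, this extension has a smooth projective model $X$ on which $(y_C)_{C\in\cC}$ defines a morphism to projective space. This morphism is generically finite. Let $H$ be the pullback of a hyperplane, and let $D_C$ be $d_C$ times the pullback of the $C$-th coordinate hyperplane. Then $H^2>0$, $D_C\sim_\QQ d_CH$, and
\[\nu(D_C)=d_C\bigl(\nu(y_C)-\min_{C'}\nu(y_{C'})\bigr).\]
Thus $(\nu(D_C))_C$ is the unique nonnegative lift with a zero coordinate of the point of $\Trop(X^\circ)$ given by $\nu$. These lifts form $|\Delta|$.
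\end{proof}

\begin{prop}\label{prop:converse}
Suppose that $\Sigma(c)$ has a linear model. Then there are a smooth projective surface $X'$, a $\QQ$-divisor $H'$ with $H'^2>0$, and a morphism $X'\to Y_k$ under which each $L_i$ pulls back to a class numerically equivalent to $c_iH'$.
\end{prop}
\begin{proof}
Let $X$ be the model and $K$ an algebraic closure of $k(X)$. We attach an element of $K$ to each vertex of $\hG$, and show that this assignment respects enough sums and products to preserve (R1) and (R2). We use twice the following observation:
\begin{equation}\label{eq:unique}
\text{an element $\xi\in K\setminus k$ is determined by the divisors of $\xi$ and $1+\xi$.}
\end{equation}
Indeed, $1+b\xi\doteq1+\xi$ with $b\in k^*$ forces $b=1$.

\smallskip
\emph{Step 1: all blocks have the same exponent.}
In a block containing an edge $ab$, choose $y_{vv'}\in K$ with divisor $D_{vv'}-D_{ab}$. By Lemma~\ref{lem:blocks}, these satisfy the hypotheses of Lemma~\ref{lem:K4}; for (b), note that elements with rationally independent valuations are algebraically independent. So the block has an admissible exponent, and blocks sharing a triangle have the same exponent.

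Any two blocks are joined by a chain in which consecutive blocks share a triangle. To see this, consider first a block $\{f,g,z_e^1,z_e^2\}$. One endpoint of $e$, say $f$, lies on another edge $e'$, and we replace $g$ by $z_{e'}^1$. In a block with one vertex of $\Gamma$, replace that vertex by $z_*^1$. A block of four apexes can be changed one vertex at a time to the form $\{z_*^1,z_*^2,z,z'\}$. Blocks of this form are joined to each other because $\Gamma$ is connected. Let $\lambda$ be the common exponent.

\smallskip
\emph{Step 2: labeling the vertices.}
Write $D_*$ for the divisor of the edge $z_*^1z_*^2$. Given labels $\phi(v),\phi(v')\in K$, call the edge $vv'$ \emph{correct} if $\phi(v)-\phi(v')$ has divisor $\lambda(D_{vv'}-D_*)$.

Suppose that $ab$ is correct and $\{a,b,v,v'\}$ is a block. Apply to the points given by Lemma~\ref{lem:K4} the affine map of $K$ taking $p_a,p_b$ to $\phi(a),\phi(b)$. This gives labels making all six edges correct. By \eqref{eq:unique}, applied to $(\phi(v)-\phi(a))/(\phi(a)-\phi(b))$, exactly one label of $v$ makes $av$ and $bv$ correct. Consequently, if the five edges other than $vv'$ are correct, then so is $vv'$.

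Put $\phi(z_*^1)=0$ and $\phi(z_*^2)=1$. Label every other apex so that its edges to these two are correct. The blocks $\{z_*^1,z_*^2,z,z'\}$ show that all edges between apexes are correct. For each vertex $f$ of $\Gamma$, choose an edge $e$ containing it, and label $f$ so that $fz_e^1$ and $fz_e^2$ are correct. The blocks $\{z_e^1,z_e^2,f,z\}$ show that all new edges at $f$ are correct. Finally, for each edge $e=fg$ of $\Gamma$, the block $\{z_e^1,z_e^2,f,g\}$ shows that $fg$ is correct. After subtracting one element from all labels, we may assume $\phi(0)=0$.

\smallskip
\emph{Step 3: sums.}
Let $t$ be a step, and suppose that $f$ and $f+t$ are vertices. Comparing divisors gives
\[\phi(f+t)-\phi(f)=b(f,t)\phi(t),\qquad b(f,t)\in k^*.\]
Let $u$ be a step whose exponent vector differs from that of $t$. Since all $\be_x$ lie in $|\Delta|$, the elements $\phi(t)$ and $\phi(u)$ have different divisors, so they are linearly independent over $k$. If $f,f+t,f+u,f+t+u$ are vertices, computing $\phi(f+t+u)-\phi(f)$ in two ways gives $b(f+u,t)=b(f,t)$.

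Suppose instead that $u$ has the same exponents as $t$. Any basic factor of $u$ belongs to a triple $\{x_i,x,x_i+x\}$ and is a signed sum of the other two members. Hence $u=u_1+u_2$, where $u_1,u_2$ are steps whose exponent vectors differ from that of $t$. If $f$ is a sum of at most $B-1$ steps, two applications of the previous case give $b(f+u,t)=b(f,t)$.

By induction, $b(f,t)=b(0,t)=1$ whenever $f$ is a sum of at most $B$ steps. Therefore
\begin{equation}\label{eq:add}
\phi(t_1+\dots+t_j)=\phi(t_1)+\dots+\phi(t_j)\qquad\text{for steps $t_1,\dots,t_j$ with $j\leq B+1$.}
\end{equation}

\smallskip
\emph{Step 4: products.}
Fix a share $x$ of $L_i$. For a step $hx_i$ having $x_i$ as a factor, put $\xi=\phi(hx)/\phi(hx_i)$. Its divisor is $\lambda(D_x-D_{x_i})$. By \eqref{eq:add}, $1+\xi=\phi(h(x_i+x))/\phi(hx_i)$, whose divisor is $\lambda(D_{x_i+x}-D_{x_i})$. By \eqref{eq:unique}, $\xi$ does not depend on $h$. Denote it by $\xi_x$, and put $\xi_{x_i}=1$.

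Let $t_0=\prod_ix_i^N$. For $\gamma\in\Omega$, the ratio $\psi(\gamma)=\phi(\gamma t_0)/\phi(t_0)$ lies in $k^*$, and $\psi(\pm1)=\pm1$ by \eqref{eq:add}. Replacing one factor at a time, we obtain
\begin{equation}\label{eq:mult}
\phi\Bigl(\gamma\prod_xx^{m_x}\Bigr)=\psi(\gamma)\,\phi(t_0)\prod_x\xi_x^{m_x}
\end{equation}
for every step that involves only letters.

\smallskip
\emph{Step 5: the morphism.}
Put $\zeta_{il}=\sum_j\xi_{x_{ilj}}$. Apply \eqref{eq:add} and \eqref{eq:mult} to the relations. By (R1), the $\zeta_{il}$ satisfy the equations of $Y$. By (R2), for each $i$, the $\zeta_{il}$ have the same $k$-span as the $\xi_x$ for the letters $x$ of $L_i$.

Let $X'\to X$ be a generically finite morphism from a smooth projective surface whose function field contains all $\xi_x$. There are at least five letters of $L_i$, while points of $|\Delta|$ have at most three nonzero coordinates. So the divisors $D_x$ of these letters have no common point. Since $\xi_x$ has divisor $\lambda(D_x-D_{x_i})$, the $\xi_x$ span a base-point-free linear system in the pullback of $\lambda D_{x_i}$. Hence the $\zeta_{il}$ define a morphism $X'\to Y_k$ under which $L_i$ pulls back to that divisor. Take $H'$ to be the pullback of $\lambda H$.
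\end{proof}

\section{Elliptic curves and Diophantine sets}\label{sec:dioph}

Fix a computably enumerable set $S$ of positive integers. We first describe $S$ by quadratic forms that have no rational zeros at infinity.

\begin{lem}\label{lem:quadrics}
There is a finite set $\cQ$ of integral quadratic forms in variables $a=(a_0,\dots,a_m)$, two of which are called $x$ and $y$, with the following properties. Write $\theta=\sum_ia_i^2$.
\begin{enumerate}
\item[(i)] The form $\theta-5x^2$ belongs to $\cQ$.
\item[(ii)] Every nonzero rational common zero of $\cQ$ has $a_0\neq0$.
\item[(iii)] A positive integer $t$ lies in $S$ if and only if $\cQ$ has an integral common zero with $a_0=1$ and $x=ty$.
\end{enumerate}
\end{lem}
\begin{proof}
By the theorem of Davis, Putnam, Robinson and Matiyasevich \cite{Mat}, there is an integer polynomial $G(\tau,b)$ such that, for $t\geq1$, the equation $G(t,b)=0$ has an integral solution $b$ exactly when $t\in S$. After adding unknowns for products, we may replace $G$ by a system of equations of degree at most two. Homogenize these to quadratic forms using $a_0$. Add the variables $x,y,z$, four slack variables, and the forms
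\[z^2-2x^2-a_0^2,\qquad \tau y-a_0x,\qquad \theta-5x^2.\]
A rational zero with $a_0=0$ has $x=0$, hence $\theta=0$. This proves (ii).

An integral zero with $a_0=1$ has $x\neq0$. If $x=ty$, then $\tau=t$, so $t\in S$. Conversely, let $t\in S$, put $\tau=t$, and fix a solution $b$. Choose a large solution of Pell's equation $z^2-2t^2y^2=1$, and put $x=ty$. Since $x^2+y^2+z^2\leq4x^2+1$, the squares of the variables chosen so far sum to at most $5x^2$. Lagrange's four-square theorem supplies the slack variables.
\end{proof}

Let $E$ be any elliptic curve over $F$, with origin $o$. For morphisms $f,g$ from a variety to $E$, define a class in its Picard group by
\[\langle f,g\rangle=(f+g)^*[o]-f^*[o]-g^*[o].\]
By the theorem of the cube \cite{Mum}, this pairing is symmetric and biadditive, and $\langle f,f\rangle=2f^*[o]$. For a form $q=\sum_{i\leq j}q_{ij}a_ia_j$ and a morphism $P=(P_0,\dots,P_m)$ to $A=E^{m+1}$, put $q(P)=\sum_{i\leq j}q_{ij}\langle P_i,P_j\rangle$. In particular, $\theta(P)$ is the pullback of an ample class on $A$.

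Let $\widetilde A$ be the blowup of $A$ at the origin, and put $Y=\widetilde A\times A$. Let $P,Q\colon Y\to A$ be the two natural maps, and let $\mathrm{Ex}\subset Y$ be the exceptional divisor. Let $W\subset\Pic(Y)$ consist of $0$ and the following classes.
\begin{enumerate}
\item[(W1)] $q(P)$, $q(Q)$ and $q(P+Q)$, for $q\in\cQ$.
\item[(W2)] $\langle P_i,Q_j\rangle-\langle P_j,Q_i\rangle$, for all $i,j$.
\item[(W3)] $Z=P_0^*[o]-\mathrm{Ex}$.
\end{enumerate}
Finally, put $\Theta=\theta(P)+\theta(Q)$ and $R=\langle P_x,P_y\rangle+\langle Q_x,Q_y\rangle$.

\begin{prop}\label{prop:dioph}
Let $t$ be a positive integer.
\begin{enumerate}
\item[(a)] If $t\in S$, then $Y_k$ contains a smooth projective surface on which $\Theta-5tR$ and all classes in $W$ are trivial.
\item[(b)] Suppose that $X\to Y_k$ is a morphism from a smooth projective surface on which $\Theta^2>0$, and on which $\Theta-5tR$ and all classes in $W$ are numerically trivial. Then $t\in S$.
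\end{enumerate}
\end{prop}
\begin{proof}
(a) Let $a$ be a zero as in Lemma~\ref{lem:quadrics}(iii). Since $a_0=1$, the map $E\to A$ with coordinates $[a_i]$ is a closed embedding. It lifts to $\widetilde A$, and the exceptional divisor pulls back to the reduced point $o$. This gives an embedding $E\times E\to Y$ on which $Z$ is trivial. The classes (W1) and (W2) are trivial by biadditivity. So is $\Theta-5tR$, because $\theta(a)=5x^2=5txy$.

(b) We use (W1) to find an elliptic curve in $A$, (W2) to show that its slope is rational, and (W3) to show that its slope is integral.

By Lemma~\ref{lem:quadrics}(i), $\theta(P)\equiv10P_x^*[o]$ on $X$, so $\theta(P)^2=0$. Thus $P(X)$ has dimension at most one. The same holds for $Q(X)$ and $(P+Q)(X)$. Since $\Theta^2>0$, the image of $X$ in $A\times A$ is a surface. It is therefore $C_1\times C_2$ for two curves $C_1,C_2$, and $C_1+C_2$ is also a curve. All translates $C_1+p$ with $p\in C_2$ equal this last curve, so $C_2-C_2$ lies in the stabilizer of $C_1$. Hence $C_1$ and $C_2$ are translates of one elliptic curve $C\subset A$. The image of $X$ in $Y$ is $\widetilde C_1\times C_2\cong C\times C$, where $\widetilde C_1$ is the strict transform. By the projection formula, the assumed numerical relations hold on this image.

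Let $\alpha_i\colon C\to E$ be the coordinate homomorphisms. For homomorphisms $\alpha,\beta\colon C\to E$, we have
\[\deg\langle\alpha,\beta\rangle=\deg(\alpha+\beta)-\deg\alpha-\deg\beta=\tr(\hat\alpha\beta),\]
where the hat denotes the dual homomorphism. Translations do not change these degrees. Put $\eta=\hat\alpha_i\alpha_j-\hat\alpha_j\alpha_i$. Restricting (W2) to the graph of $\hat\eta$ gives $0=\tr(\eta\hat\eta)=2\deg\eta$. So $\hat\alpha_i\alpha_j$ equals its dual, and is therefore multiplication by a rational number. Choosing $i$ with $\alpha_i\neq0$ and composing with $\alpha_i$, we find $\alpha_j=a_j\alpha_i$ in $\mathrm{Hom}(C,E)\otimes\QQ$ for a nonzero vector $a\in\QQ^{m+1}$.

On $\widetilde C_1\times\{p\}$, the class $q(P)$ has degree $2q(a)\deg\alpha_i$. Thus $a$ is a common zero of $\cQ$ and of $\theta-5txy$. By Lemma~\ref{lem:quadrics}(ii), $\alpha_0\neq0$, so we may take $i=0$ and $a_0=1$. Then $x\neq0$ and $x=ty$.

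On the same curve, $\mathrm{Ex}$ has degree $0$ or $1$ because $C_1$ is smooth. Since $Z$ has degree zero, $\deg\alpha_0=1$. Hence each $a_j=\alpha_j\alpha_0^{-1}$ is a rational number lying in $\mathrm{End}(E_k)$, and so is an integer. Lemma~\ref{lem:quadrics}(iii) gives $t\in S$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
The class $Z$ is ample relative to $Y\to A\times A$, so $L=M\Theta+Z$ is ample for some positive integer $M$. Choose $M'$ so large that
\[L_w=M'L+w\quad(w\in W),\qquad L_\infty=M'L+R\]
are all very ample. Let $\Delta$ be the fan attached to $Y$ and these bundles in Section~\ref{sec:fan}. Put
\[c_w=1\quad(w\in W),\qquad c_\infty=1+\frac1{5MM't},\qquad\Sigma_t=\Sigma(c).\]
The vector $5MM't\,\bd$ has the form $u+tv$ for fixed integer vectors $u,v$. By Proposition~\ref{prop:balanced}, $\Sigma_t$ is uniquely balanced.

On a surface mapping to $Y$, the classes $L_i/c_i$ all agree exactly when $\Theta-5tR$ and all classes in $W$ vanish. Their common value is then $MM'\Theta$. This holds for $\QQ$-linear equivalence and for numerical equivalence. If $t\in S$, then $\Sigma_t$ is realizable by Propositions~\ref{prop:dioph}(a) and~\ref{prop:forward}. If $\Sigma_t$ is realizable, then $t\in S$ by Lemma~\ref{lem:model} and Propositions~\ref{prop:converse} and~\ref{prop:dioph}(b). Taking $S$ noncomputable proves undecidability.
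\end{proof}

\begin{rmk}\label{rmk:valued}
Theorem~\ref{thm:main} also holds over any algebraically closed valued field $k'$ containing $k$ as a trivially valued subfield, such as the complex Puiseux series. Indeed, if an algebraic set over $k'$ has tropicalization $|\Sigma_t|$, then its tropicalization for the trivial valuation is the recession fan \cite[Section 3.5]{MS}, which is again $|\Sigma_t|$.
\end{rmk}

\begin{cor}
No computable function of a realizable uniquely balanced fan in $\RR^n$ bounds the least degree in $\PP^n$ of a realization, where $n$ is a suitable constant.
\end{cor}
\begin{proof}
A variety of degree at most $e$ is the zero set of $n+1$ polynomials of degree at most $e$. The existence of such polynomials whose zero set has a given tropicalization is a sentence in the decidable theory of algebraically closed nontrivially valued fields of equal characteristic $\operatorname{char}k$ \cite{Rob}. By Remark~\ref{rmk:valued}, a computable bound would decide every computably enumerable $S$ whose fans lie in $\RR^n$.
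\end{proof}

\section{Codimension two and toric fourfolds}\label{sec:four}

A general projection to $\RR^4$ is injective on a two-dimensional fan, but it discards most of the characters. We recover them in two stages: the Hodge index theorem restores the numerical equivalences, and the next lemma restores the linear equivalences that we need. Its use of logarithmic forms follows the approach of Pereira \cite{Per} to the following theorem of Totaro \cite[Theorem 2.1]{Tot}. On a smooth complex projective variety, three or more pairwise disjoint, connected, nonzero effective divisors with proportional classes in $H^2(X,\QQ)$ are rational multiples of fibers of one morphism with connected fibers onto a smooth curve.

\begin{lem}\label{lem:linear}
If $k=\CC$ or $k=\overline{\FF}_p$, then every model of $\Sigma(c)$ is linear.
\end{lem}
\begin{proof}
Over $\overline{\FF}_p$, numerically trivial line bundles are torsion. Let $k=\CC$, and fix a block with vertices $1,2,3,4$. We may blow up $X$ freely.

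For a triangle $ijl$, blow up so that there is a $\QQ$-divisor $G$ with
\[\nu(G)=\min\{\nu(D_{ij}),\nu(D_{il}),\nu(D_{jl})\}\qquad\text{for all }\nu.\]
By Lemma~\ref{lem:blocks}, the divisors $D_{ij}-G$, $D_{il}-G$ and $D_{jl}-G$ are effective, nonzero and pairwise disjoint. They are numerically equivalent, so their connected components have square zero and are mutually orthogonal. By the Hodge index theorem, these components have proportional classes. Totaro's theorem gives a fibration $f_{ijl}$ over a curve from which all three divisors are pulled back. Different triangles give different fibrations. Otherwise, the differences of the three divisors at a common vertex would be pulled back from one curve, contradicting Lemma~\ref{lem:blocks}(b).

A numerically trivial $\QQ$-divisor $D$ is the residue divisor of a unique closed logarithmic one-form $\omega(D)$ with purely imaginary periods. This form is linear in $D$ and commutes with pullback. Regard the forms $\omega_{ij}=\omega(D_{ij}-\delta H)$ as points in the two-dimensional $\CC(X)$-vector space of rational one-forms. The differences within a triangle $ijl$ are nonzero and pulled back by $f_{ijl}$. So the three points of a triangle are distinct and collinear, while $\omega_{14},\omega_{24},\omega_{34}$ are not collinear. For $ij\in\{12,23,31\}$, define $h_{ij}$ by
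\begin{equation}\label{eq:menelaus}
\omega_{ij}-\omega_{j4}=h_{ij}(\omega_{ij}-\omega_{i4}).
\end{equation}
This is a nonzero rational function pulled back by $f_{ij4}$, and Menelaus' theorem gives $h_{12}h_{23}h_{31}=1$.

Write $d\log h_{ij}=\lambda_{ij}(\omega_{i4}-\omega_{j4})$, where $\lambda_{ij}$ is also pulled back by $f_{ij4}$. The three left sides sum to zero, so $\lambda_{12}=\lambda_{23}=\lambda_{31}$. This function is pulled back by two different fibrations, so it is a constant $\lambda$. If $\lambda=0$, then $h_{12}$ is constant. Residues in \eqref{eq:menelaus} would then give a nontrivial linear relation among three disjoint nonzero divisors, which is impossible. Hence $\lambda\neq0$, and taking residues gives $\operatorname{div}h_{12}=\lambda(D_{14}-D_{24})$. So $D_{14}\sim_\QQ D_{24}$, and the lemma follows by symmetry.
\end{proof}

We use the following facts from \cite[Sections 2 and 3]{KP}. A $d$-dimensional subvariety of a torus has a given positively weighted simplicial $d$-dimensional fan as its tropicalization if and only if its closure in the associated toric variety is proper and has intersection number with each $V(\sigma)$, $\dim\sigma=d$, equal to the weight of $\sigma$. Such subvarieties are the points of a scheme of finite type over $\ZZ$, so their existence over $k$ depends only on the characteristic.

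\begin{proof}[Proof of Theorem~\ref{thm:weighted}]
We may assume $k=\CC$ or $k=\overline{\FF}_p$. First let $(d,n)=(2,4)$. Take the fans $\Sigma_t=\Sigma(c)$ for a noncomputable $S$. Let $v_\rho$ be the ray generators and $w$ the positive top cycle from Proposition~\ref{prop:balanced}. We can compute an integral linear map $\pi$ to $\RR^4$ that is injective on the span of any two cones of $\Sigma_t$. Then $\Sigma'_t=\pi(\Sigma_t)$ is a fan, and $w$ is a top cycle on it with respect to the generators $\pi(v_\rho)$. We show that a multiple of this weighted fan is the tropicalization of a variety if and only if $t\in S$.

If $t\in S$, the weights of a realization of $\Sigma_t$ are proportional to $w$. Its image under the monomial map given by $\pi$ realizes a multiple of $(\Sigma'_t,w)$ by the pushforward formula \cite{ST}.

Conversely, suppose that a surface realizes $(\Sigma'_t,\mu w)$. Let $X$ be a resolution of its closure in the toric variety of $\Sigma'_t$. Identify $|\Delta|$, $|\Sigma_t|$ and $|\Sigma'_t|$. Each conewise linear function $\ell$ with rational coefficients defines a toric $\QQ$-Cartier divisor. Let $D(\ell)$ be its pullback to $X$, so that $\nu(D(\ell))$ is the value of $\ell$ at the point given by $\nu$. Write $D_\rho$ for the divisor of the function equal to $1$ at $v_\rho$ and $0$ at the other generators. For $\rho\neq\rho'$, the number $D_\rho\cdot D_{\rho'}$ is $\mu w(\rho\rho')$ if the rays are adjacent and $0$ otherwise.

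Consider the vector $\sum_{\rho'}(D_\rho\cdot D_{\rho'})v_{\rho'}$, where the sum includes $\rho'=\rho$. It is a multiple of $v_\rho$, because $w$ is balanced on $\Sigma_t$. It is killed by $\pi$, because characters give principal divisors. Hence it is zero. Therefore, if $\ell$ is linear on $\RR^\cC/\RR\bd$, then $D(\ell)$ is orthogonal to every $D_\rho$.

Let $D_C$ be the divisor of the $C$-th coordinate function on $|\Delta|$. These divisors are effective, and their valuation vectors form $|\Delta|$. By the previous paragraph, each difference $D_C/d_C-D_{C'}/d_{C'}$ is orthogonal to all $D_\rho$, and in particular has square zero. Fix an unlinked pair $C,C'$ and put $H=D_C/d_C$. Then
\[H^2=\frac{D_C\cdot D_{C'}}{d_Cd_{C'}}=\mu>0.\]
By the Hodge index theorem, all these differences are numerically trivial. Thus $X$ is a model of $\Sigma(c)$. It is linear by Lemma~\ref{lem:linear}, so $t\in S$ by Propositions~\ref{prop:converse} and~\ref{prop:dioph}(b).

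For general $(d,n)$, use $\Sigma'_t\times\RR^{d-2}\times\{0\}\subset\RR^n$. On a realization, the last $n-d-2$ coordinates are constant. The realization is also invariant under the subtorus corresponding to $\RR^{d-2}$ \cite[Section 5]{KP}. So it is the product of a realization of $\Sigma'_t$, a torus and a point.
\end{proof}

\begin{cor}\label{cor:toric}
No algorithm decides, given a smooth projective toric fourfold $V$ over $k$ and a class $\eta\in A_2(V)_\QQ$, whether a positive multiple of $\eta$ is the class of an irreducible surface.
\end{cor}
\begin{proof}
Compute a unimodular projective fan $\Phi$ in $\RR^4$ that refines the coordinate orthants and contains a subdivision $\Sigma''$ of $\Sigma'_t$. After barycentric subdivision, every cone of $\Phi$ whose rays lie in $\Sigma''$ belongs to $\Sigma''$. Let $V$ be the toric variety of $\Phi$. Extending the weights of $\Sigma''$ by zero defines a class $\eta$ \cite{FS}. If $t\in S$, the closure of a realization represents a multiple of $\eta$.

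Conversely, let an irreducible surface $X$ represent a positive multiple of $\eta$. It meets $V(\sigma)$ for every maximal cone $\sigma$ of $\Sigma''$. If $X\subset V(\rho)$ for a ray $\rho$, then each such $\sigma$ lies in a common cone with $\rho$, so $\Sigma''$ lies in a closed coordinate half-space. This is impossible for a positively balanced fan spanning $\RR^4$. Thus $X$ meets the dense torus.

Let $\rho$ be a ray outside $\Sigma''$. Represent an ample class by an invariant divisor $H$ not involving $V(\rho)$. Then $\eta\cdot V(\rho)\cdot H=0$, so $X$ is disjoint from $V(\rho)$. Hence $X$ lies in the toric variety of $\Sigma''$. By the criterion above, it realizes a multiple of $(\Sigma'_t,w)$, and so $t\in S$.
\end{proof}

The projected fans $\Sigma'_t$ may carry balanced weightings that are not multiples of $w$. We do not know whether realizability of supports alone, with no condition on the weights, is already undecidable in $\RR^4$.

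\end{document}
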